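# A golden-ratio approximation for Steiner Forest

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\varepsilon>0$ we give a randomized polynomial-time $(\varphi+\varepsilon)$-approximation algorithm for Steiner Forest, where $\varphi=(1+\sqrt5)/2<1.619$. The best previous ratio was $1.994$, due to Gupta and Traub.

## 1. Introduction

An instance $I$ of Steiner Forest consists of a graph $G=(V,E)$, nonnegative rational edge costs $c$, and a set $\mathcal D$ of vertex pairs called *demands*. The task is to find a cheapest edge set that connects the two ends of every demand. We write $\mathrm{opt}(I)$ for its cost.

**Previous results.** Agrawal, Klein and Ravi [1] gave a 2-approximation by moat growing; see also Goemans and Williamson [9]. Ahmadi, Gholami, Hajiaghayi, Jabbarzade and Mahdavi [2] obtained the ratio $2-10^{-11}$. Gupta and Traub [11] improved it to $1.994$, which to our knowledge is the best ratio known. The factors $16/9$ [7] and $8/5$ [3] concern the rounding of half-integral LP solutions and do not give approximation algorithms for general instances. For the special case of Steiner Tree, the ratio $\ln4+\varepsilon$ is known [6].

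**Theorem 1.** *For every fixed $\varepsilon>0$ there is a randomized polynomial-time algorithm for Steiner Forest that always returns a feasible solution and has expected cost at most $(\varphi+\varepsilon)\,\mathrm{opt}(I)$.*

By Markov's inequality and repetition, the same ratio can be achieved with high probability. Unlike the algorithms of [2, 11], ours is randomized. The exponent of its running time depends on $\varepsilon$ and is very large.

**Approach.** We repeatedly pay to simplify the instance, and compare the payment with the resulting decrease of the optimum. Growing a moat costs 2 per unit and decreases the optimum by the number of optimal edges crossing the moat. So only moats crossed once are a problem. We isolate a bounded range of distance scales and treat these moats in three ways.

1. In sparse regions we solve subinstances exactly, and keep moats growing until they have paid for those solutions (Section 5).
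2. In dense regions, the short optimal trees are handled by buying solutions to small sets of demands, with probabilities given by a linear program (Section 6).
3. The long optimal trees in dense regions are handled by loss contraction, adapted to terminals with different lifetimes (Section 7).

The golden ratio arises from giving weight 1 to moat growing and weight $1/\varphi$ to buying a short optimal tree. A moat that the tree crosses once then costs $2+1/\varphi$ for a decrease of $1+1/\varphi$. A moat that it crosses twice costs $2+2/\varphi$ for a decrease of 2. Both ratios equal $\varphi$.

**Credit for ideas.** Our framework is a randomized form of local ratio [5]. Timed moat growing is from [10, 12]. Extending moats and buying "autarkic" groups of demands are ideas of [2], developed in [11]. Measuring the saving in moat growth by a submodular function is due to [11], following Zelikovsky's relative greedy algorithm [14]. Loss contraction is due to Robins and Zelikovsky [13], and Lemma 4 uses ball growing as in [4].

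Apart from linear programming, the only result we use without proof is that a minimum Steiner tree on a constant number of terminals can be found in polynomial time [8]. By enumerating partitions of the demands, the same holds for Steiner Forest with a constant number of demands.

## 2. Moves

We assume that $G$ is connected and, after contracting zero-cost edges, that all costs are positive. Parallel edges are allowed, and demands with equal ends are dropped. A set $U\subseteq V$ *separates* a pair if it contains exactly one of its ends. Let $\mathrm{sep}(U)$ be the set of demands separated by $U$.

For the analysis, fix an optimal forest $F^*$. Put $\deg(U)=|F^*\cap\delta(U)|$, and let $F^*[U]$ be the set of edges of $F^*$ with both ends in $U$.

Fix $\varepsilon$ such that $1/\varepsilon\ge2$ is an integer, and a rational $\rho$ with $\varphi\le\rho\le\min\{2,\varphi+\varepsilon\}$. Then
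$$1/\rho\le\rho-1\qquad\text{and}\qquad 3/5\le\rho-1 .$$
Throughout, $O(\cdot)$ hides absolute constants only.

A *move* for $I$ consists of:

- an instance $I'$ with smaller $|V|+|\mathcal D|$ and with $\mathrm{opt}(I')\le\mathrm{opt}(I)$;
- a *price* $p$;
- a polynomial-time procedure that turns any solution of $I'$ into a solution of $I$ costing at most $p$ more.

Its *drop* is $\Delta=\mathrm{opt}(I)-\mathrm{opt}(I')$. The algorithm never needs to know the drop.

A *deletion move* buys edges connecting a nonempty set of demands and deletes those demands. It *frees* an edge of $F^*$ if that edge lies on the $F^*$-path of no remaining demand. Its drop is at least the cost of the freed edges.

**Proposition 2.** *If $\mathcal D\ne\emptyset$, one can compute in polynomial time a list of moves and weights $\lambda_i\ge0$, not all zero, whose prices and drops satisfy*
$$\sum_i\lambda_ip_i\le(\rho+O(\varepsilon))\sum_i\lambda_i\Delta_i .$$

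*Proof of Theorem 1.* Choose a move with probability proportional to its weight, recurse, and convert the solution. Let $\alpha=\rho+O(\varepsilon)$ be the factor in Proposition 2. By induction, the expected cost is at most
$$\mathbb E\big[p+\alpha\,\mathrm{opt}(I')\big]=\alpha\,\mathrm{opt}(I)+\mathbb E[p-\alpha\Delta]\le\alpha\,\mathrm{opt}(I).$$
The recursion has depth at most $|V|+|\mathcal D|$, and encoding lengths stay polynomial (see Section 8). Finally, rescale $\varepsilon$. ∎

The rest of the paper proves Proposition 2.

## 3. Moat growing

A *schedule* specifies a time horizon and, for each vertex, a finite union of intervals $[a,b)$ during which the vertex is *awake*. It defines a *run* as follows.

Each vertex $v$ has a radius $r_v$, initially 0. An edge $uv$ is *tight* if $r_u+r_v\ge c_{uv}$. The *components* are those of the graph of tight edges. A component is *active* if it contains an awake vertex. The radii of all vertices in active components grow at unit rate.

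Let $y_U$, the *growth* of $U$, be the total time during which $U$ is an active component. Sets with $y_U>0$ are *moats*. They form a laminar family, and at the end $r_v=\sum_{U\ni v}y_U$.

The *residual instance* is obtained by contracting every final component and giving each remaining edge $uv$ the cost $c_{uv}-r_u-r_v>0$.

The following facts are standard [1, 9, 12]. They also hold when some edges have cost zero.

**Lemma 3.**

(a) *(Packing.) Every edge $e$ satisfies $\sum_{U:e\in\delta(U)}y_U\le c_e$.*

(b) *(Monotonicity.) If costs are lowered and the schedule is kept, then at every time the radii are at least as large and the partition into components is at least as coarse.*

(c) *Suppose that throughout the run every component separating a demand is active. Then any solution of the residual instance can be efficiently turned into a solution of $I$ costing at most $2\sum_Uy_U$ more.*

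(d) *Let $W$ be a component at time $t$, and let $g$ be the total growth of subsets of $W$ up to time $t$. Then $W$ has diameter at most $2g$. Moreover, let $P$ be a set of pairs in $W$ such that, before time $t$, every component separating a pair of $P$ is active. Then one can efficiently find a forest in $W$ of cost at most $2g$ that connects all pairs of $P$.*

*Proof.* Perform simultaneous merges one edge at a time, and let $K$ be the forest of edges used for merges. It contains a spanning tree of every component that ever occurs.

(a) For $e=uv$, the sum increases only while $u$ and $v$ lie in different components. During that time it equals $r_u+r_v<c_e$. Note that equality holds in (a) for the edges of $K$.

(b) If the claim about radii holds at some time, then so does the claim about components. Hence every vertex that grows in the old run also grows in the new one, until the next event in either run. Induct over the events.

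(c) Let $F'$ be a residual solution, which we may assume is a forest. Then $K\cup F'$ is a forest solving $I$. Prune it to an inclusion-minimal solution $F$. The cost $c(F)$ exceeds the residual cost of $F'$ by at most $\sum_Uy_U|F\cap\delta(U)|$.

Fix a time and contract the components at that time. Then $F$ becomes a forest, and by minimality none of its leaves is inactive. So the total degree of the active components is at most twice their number. Integrate over time.

(d) A path in $K$ crosses each moat at most twice, which gives the diameter bound. This also applies to the intermediate sets formed during a simultaneous merge. For the second claim, prune $K[W]$ with respect to $P$ and argue as in (c). ∎

## 4. A two-stage run

We use the following integer constants, which depend only on $\varepsilon$. Choose $J\ge1$ so large that
$$\Lambda:=(J+1/\varepsilon)/\varepsilon\quad\text{satisfies}\quad(1+\varepsilon)^{J-1}\ge4\Lambda ,$$
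and put $N=(\Lambda/\varepsilon^2)^{1/\varepsilon}$ and $k=N\varepsilon^{-N}$.

### 4.1 Stage 1

Run the classical process, in which a component is active exactly when it separates a demand. Let $n(t)$ be the number of active components at time $t$, and let $Y(t)=\int_0^tn$. Stop at
$$t_1=\min\{t>0:\ t\,n(t)\le Y(t)/N\}.$$
The function $t\,n(t)-Y(t)/N$ is positive for small $t>0$, nondecreasing between merges, and eventually negative. So $t_1$ exists, and a merge occurs at time $t_1$.

Put $M=Y(t_1)$ and $t_0=\varepsilon^Nt_1$. Before $t_1$ we have $Y'/Y>1/(Nt)$, and integration gives
$$Y(t_0)\le\varepsilon M.\tag{1}$$

Let $\tau_v$ be the first time at which the component of $v$ is inactive, capped at $t_1$. The schedule in which $v$ is awake during $[0,\tau_v)$ reproduces Stage 1, because an end of a currently separated demand has always been in an active component.

**Atoms.** The components that are active at time $t_0$ are *atoms*. A demand is *live* if its ends lie in different components at time $t_0$; both of these components are then atoms. The ends of live demands are *live terminals*.

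Let $h(W)$ be the total growth of subsets of $W$ before time $t_0$. For a set $S$ of atoms, put $h(S)=\sum_{A\in S}h(A)$. Every atom $A$ has $h(A)\ge t_0$.

For each component $W$ at time $t_0$, Lemma 3(d) gives a forest $F_W$ in $W$ of cost at most $2h(W)$. It connects every demand inside $W$, and it connects all live terminals of $W$ to each other.

For each pair of atoms joined by a live demand, designate one such demand. For a set $S$ of atoms, let $\mathcal D(S)$ be the set of live demands with both ends in atoms of $S$. Let $\kappa(S)$ be the minimum cost in $G$ of connecting the designated demands in $\mathcal D(S)$. Adding the forests $F_A$ for $A\in S$ connects all of $\mathcal D(S)$, at total cost at most
$$p(S):=\kappa(S)+2h(S).$$
If $|S|\le k$, all of this can be computed in polynomial time.

**Cells.** The components at time $t_1$ are *cells*. The *mass* of a cell is the total Stage 1 growth of its subsets, so the masses sum to $M$. The distance $d$ between cells is measured in the residual instance of Stage 1.

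A cell is *open* if it separates a demand, and *closed* otherwise. There are $n(t_1)\le M/(Nt_1)$ open cells. By Lemma 3(d),
$$\text{the demands inside a cell can be connected at cost at most twice its mass.}\tag{2}$$

### 4.2 Dense and sparse regions

**Lemma 4.** *One can efficiently find numbers $s$ and $R\ge0$ with*
$$t_1\le\varepsilon s,\qquad\Lambda s\le Nt_1,\qquad R+s\le\varepsilon\Lambda s,$$
*a set of cells called seeds, and a partition of all cells into inner, outer and discarded cells, such that the following hold.*

(a) *Every open cell is a seed, and there are at most $2M/(\Lambda s)$ seeds. The inner cells are those within distance $R$ of a seed.*

(b) *The discarded cells have total mass at most $3\varepsilon M$.*

(c) *Every outer cell has mass less than $\varepsilon^2s$ and distance more than $R+s$ from every seed.*

(d) *The outer cells are partitioned into classes at pairwise distance more than $s$. Each class has mass less than $\Lambda s$ or is thin. Here a class is thin if, within distance $s$ of any one of its cells, it has mass less than $s/4$.*

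*Proof.* Let $s_i=(\Lambda/\varepsilon^2)^it_1/\varepsilon$ for $0\le i<1/\varepsilon$. The intervals $[\varepsilon^2s_i,\Lambda s_i)$ are disjoint. So we can choose $s=s_i$ such that the cells with mass in $[\varepsilon^2s,\Lambda s)$ have total mass at most $\varepsilon M$. The first two inequalities hold for this $s$.

Make every open cell a seed. Initially all cells are unmarked. While some cell has unmarked mass at least $\Lambda s$ within distance $Js$, make it a seed and mark all cells within that distance. This gives at most $M/(Nt_1)+M/(\Lambda s)\le2M/(\Lambda s)$ seeds.

Choose an integer $j$ with $J\le j<J+1/\varepsilon$ such that the cells whose distance from the set of seeds lies in $(js,(j+1)s]$ have total mass at most $\varepsilon M$. Discard these cells and put $R=js$. The cells farther away are unmarked, so each has mass less than $\Lambda s$. Discard those of mass at least $\varepsilon^2s$, which loses at most another $\varepsilon M$. Call the other far cells *candidates*.

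For a remaining candidate $x$, let $m_i(x)$ be the mass of the remaining candidates within distance $is$ of $x$. While some $x$ has $m_1(x)\ge s/4$, take the least $i\ge1$ with $m_{i+1}(x)\le(1+\varepsilon)m_i(x)$. Then $i<J$, since otherwise
$$m_J(x)\ge(1+\varepsilon)^{J-1}s/4\ge\Lambda s,$$
although all candidates are unmarked. The remaining candidates within distance $is$ of $x$ become a class, whose mass is less than $\Lambda s$. Those at distance in $(is,(i+1)s]$ are discarded. Both groups cease to be candidates.

This loop discards total mass at most $\varepsilon M$. The candidates left at the end form one thin class. The outer cells are the cells in the classes. ∎

### 4.3 Stage 2

We now continue the run. Equivalently, we start a new run on the residual graph, whose vertices are the cells. In this subsection time is measured from the start of Stage 2. The radius that a cell or vertex gains in Stage 2 is its *depth*.

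A *seed component* is a component containing a seed. An *outer component* contains an outer cell and no seed. For an outer component $W$, define:

- $\mu(W)$, the total mass of its outer cells;
- $z(W)$, the sum of $\mu(W)$ and the Stage 2 growth of subsets of $W$ so far;
- $\kappa(W)=\kappa(S)$, where $S$ is the set of atoms in its outer cells.

Seed components are always active. From time $R+s/3$ on, an outer component $W$ is active exactly while
$$2z(W)<\rho\,\kappa(W).\tag{3}$$
Nothing else is active. Since open cells are seeds, every component separating a demand is active. We simulate this process up to time $R+2s/3$.

**Lemma 5.**

(a) *From time $R$ on, every inner cell lies in a seed component.*

(b) *No component contains an outer cell together with a seed or with an outer cell of another class.*

(c) *The outer cells of an outer component contain at most $k$ atoms. Hence (3) can be evaluated in polynomial time.*

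*Proof.* (a) By induction along a shortest path, a cell at distance $a$ from a seed belongs to that seed's component from time $a$ on.

(b) Call seeds and outer cells *sources*. At time $t$, give each seed the *age* $t$ and each outer cell the age $\max\{0,t-R-s/3\}$. Components without a source are single cells of depth 0.

Until the first forbidden merge, every cell $v$ in a component with a source satisfies
$$d(x,v)+\mathrm{depth}(v)\le\mathrm{age}(x)$$
for some source $x$ in that component. Indeed, this is preserved by growth and by absorbing a cell of depth 0 along a tight edge.

The first forbidden merge therefore yields sources $x,x'$ on its two sides with $d(x,x')\le\mathrm{age}(x)+\mathrm{age}(x')$. This sum is at most $R+s$ for a seed and an outer cell, and at most $2s/3$ for two outer cells. Both cases contradict Lemma 4.

(c) By (2), $\kappa(W)\le2\mu(W)$. Both $z$ and $\mu$ are additive under merges, and $W$ grows only while $z(W)<\rho\kappa(W)/2\le2\mu(W)$. So $z(W)\le2\mu(W)$ always holds. By Lemma 3(d), applied to the graph of cells, $W$ has $d$-diameter at most $2\mu(W)$.

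In a thin class, consider the first merge that creates a set $W$ with $\mu(W)\ge s/4$, performing merges one at a time. Then $\mu(W)<s/2$, so $W$ has diameter less than $s$. This contradicts thinness.

Thus $\mu(W)<\Lambda s$ in every class. Each atom accounts for mass at least $t_0$, and $\Lambda s/t_0\le Nt_1/t_0=k$. ∎

Call an outer cell *shallow* at a given time if its component is active and its depth is less than $\varepsilon s$. Each cell is shallow for total time at most $\varepsilon s$. By averaging, at some time in $[R+s/3,R+2s/3)$ the shallow cells have total mass at most $3\varepsilon M$. **We end Stage 2 at the first such time.** By Lemma 5(a), every inner cell then has depth at least $s/3$.

From now on, *the run* means both stages up to this stopping time. To describe it by a schedule, declare a vertex awake in Stage 2 exactly when its component is active. The total Stage 2 growth of seed components is at most
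$$\frac{2M}{\Lambda s}(R+s)\le2\varepsilon M.\tag{4}$$

### 4.4 Credit

For a subset $B$ of a final component $X$, define its *credit*
$$\Gamma(B)=c(F^*[B])+\sum_{uv\in F^*:\ u\in B,\ v\notin X}r_u .$$
The credits of disjoint subsets of $X$ sum to at most $\Gamma(X)$. Let $\Gamma=\sum_X\Gamma(X)$, summed over all final components. In the residual instance, $F^*$ costs exactly $c(F^*)-\Gamma$.

By packing,
$$\Gamma(X)\ge\sum_{U\subseteq X}y_U\deg(U).\tag{5}$$
Every Stage 1 moat separates a demand, so $\Gamma\ge M$. Let $\Gamma_{\rm in}$ and $\Gamma_{\rm out}$ be the total credits of the final seed components and the final outer components, respectively.

**Lemma 6.** *Let $B$ be a subset of a final component $X$. Suppose that $B$ is connected by $F^*[B]$ together with edges lying inside cells, and that some edge $uu'\in F^*$ has $u\in B$ and $u'\notin X$. Then $\Gamma(B)$ is at least the depth of any $v\in B$.*

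*Proof.* Consider the Stage 2 moats containing $v$. Those that contain all of $B$ have total growth at most $r_u$. Each of the others is crossed by $F^*[B]$, because it splits $B$ and splits no cell. By packing, their total growth is at most $c(F^*[B])$. ∎

## 5. Outer components

A final outer component $X$ consists of closed cells, each of which is outer or discarded. Call $X$ *finished* if $2z(X)\ge\rho\kappa(X)$.

For every finished $X$ that contains a demand, we include the move that deletes all demands inside $X$, **with weight 1**. It buys a solution attaining $\kappa(X)$, the forests $F_W$ inside $X$, and the solutions (2) for the discarded cells in $X$. Its price is
$$p_X=\kappa(X)+2h(X)+2\cdot(\text{discarded mass in }X).$$
Let $\Delta_X$ be its drop. For all other final outer components put $p_X=\Delta_X=0$.

**Lemma 7.** *Summing over the final outer components,*
$$\sum_X\big(2z(X)+p_X-\rho\Delta_X\big)\le\rho\,\Gamma_{\rm out}+O(\varepsilon)\Gamma .$$

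*Proof.* A component without demands has $z(X)=0$ and can be ignored.

*Finished components.* We claim that
$$\Gamma(X)+\Delta_X\ge2z(X).\tag{6}$$
Let $\mathcal Z$ be the family of maximal Stage 2 moats $Z\subseteq X$ with $\deg(Z)=0$. For such a moat, $F^*[Z]$ connects all demands inside $Z$. Since $Z$ grew only while (3) held, its final value of $z$ satisfies
$$z(Z)\le\rho\kappa(Z)/2\le\kappa(Z)\le c(F^*[Z]).$$
The edges of $F^*[Z]$ count fully in $\Gamma(X)$, and the move frees them. So they contribute at least $2z(Z)$ to the left side of (6).

Now let $U$ be a moat counted in $z(X)$ that lies in no member of $\mathcal Z$. Then $\deg(U)\ge1$, and by laminarity no edge of any $F^*[Z]$ crosses $U$. If $\deg(U)\ge2$, then $U$ contributes at least $2y_U$ to $\Gamma(X)$.

If $\deg(U)=1$, every demand whose $F^*$-path uses the crossing edge is separated by $U$. Such a demand lies inside $X$, because $X$ separates no demand. So the edge is freed, and $U$ contributes $y_U$ to each of $\Gamma(X)$ and $\Delta_X$. By packing these contributions add up, which proves (6).

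Since $X$ is finished, we obtain
$$2z(X)+\kappa(X)\le2z(X)(1+1/\rho)\le2\rho\,z(X)\le\rho\big(\Gamma(X)+\Delta_X\big).$$

*Unfinished components.* Here $2z(X)<\rho\kappa(X)$, so it suffices to bound $\kappa(X)$. We do so by connecting all demands in the outer cells of $X$. Start with $F^*[X]$ and the solutions (2) for the shallow cells.

Each end of a demand that is still unconnected has depth at least $\varepsilon s$. It also lies in a component of $(X,F^*[X])$ from which an edge of $F^*$ leaves $X$. By Lemma 6, there are at most $\Gamma(X)/(\varepsilon s)$ components containing such ends.

Go through these demands, buying a shortest path whenever the ends are not yet connected. This buys at most $\Gamma(X)/(\varepsilon s)$ paths. Each costs at most $2\varepsilon^2s$, by (2) and Lemma 4(c). Therefore
$$\kappa(X)\le(1+2\varepsilon)\Gamma(X)+2\cdot(\text{shallow mass in }X).$$

Finally, sum over $X$. The terms $h(X)$, the discarded masses and the shallow masses total $O(\varepsilon)M$, and $M\le\Gamma$. ∎

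## 6. Inner cells and short trees

Call an atom *inner* if it lies in an inner cell. If one end of a live demand is in an inner atom, then so is the other: either both ends share a cell, or both of their cells are open.

Let $\mathcal U$ be the family of moats that lie in inner cells and grow during $[t_0,t_1)$. Let $w_U$ be the growth of $U$ in this interval. For $U\in\mathcal U$, the set $\mathrm{sep}(U)$ is nonempty and consists of live demands between inner atoms.

### 6.1 Bundles

This subsection is used only in the analysis. For an inner atom $A$, let $T_A$ be the tree of $F_A$ that contains its live terminals. Form the graph consisting of all these trees and of $F^*[X]$ for all final seed components $X$.

A *bundle* is the vertex set $B$ of a connected component of this graph that contains some $T_A$. Let $S(B)$ be the set of inner atoms whose trees lie in $B$. The sets $S(B)$ partition the inner atoms.

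A bundle $B$ is *short* if $\Gamma(B)<s/3$, and *long* otherwise. Let $\Gamma_{\rm short}$ and $\Gamma_{\rm long}$ be the total credits of the two kinds. Then
$$\Gamma_{\rm short}+\Gamma_{\rm long}\le\Gamma_{\rm in}.\tag{7}$$

Let $B$ be short. Inner cells have depth at least $s/3$, so by Lemma 6 no edge of $F^*$ leaves $B$. Thus $F^*[B]$ connects every demand with an end in $B$, and
$$\kappa(S(B))\le\Gamma(B),\qquad|S(B)|\le k.\tag{8}$$
For the second inequality, pick a live terminal in each atom of $S(B)$. The moats containing it before time $t_0$ have total growth $t_0$, and each is crossed by $F^*[B]$. Packing gives $t_0|S(B)|\le\Gamma(B)<s\le kt_0$.

Call a moat $U\in\mathcal U$

- *long* if, for some demand in $\mathrm{sep}(U)$, the end lying in $U$ belongs to a long bundle;
- *short* if all demands in $\mathrm{sep}(U)$ lie inside one short bundle;
- *bad* if no tree of $F^*$ has exactly one edge in $\delta(U)$.

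Let $w_{\rm long}$, $w_{\rm short}$ and $w_{\rm bad}$ be the corresponding sums of $w_U$, and let $w_{\rm all}=\sum_{U\in\mathcal U}w_U$.

**Lemma 8.** $\;2w_{\rm all}-w_{\rm long}-w_{\rm short}+w_{\rm bad}\le\Gamma_{\rm in}$.

*Proof.* By (5), it suffices to show for each $U\in\mathcal U$ that
$$2-[U\text{ long}]-[U\text{ short}]+[U\text{ bad}]\le\deg(U).$$
This is clear if $\deg(U)\ge3$. It also holds if $\deg(U)=2$ and two different trees cross $U$, because then $U$ is not bad.

In the remaining cases a single tree of $F^*$ crosses $U$, and it contains all demands of $\mathrm{sep}(U)$. Take one of these demands, and let $B$ be the bundle containing its end in $U$. If $B$ is long, then $U$ is long. If $B$ is short, it contains the whole tree, so $U$ is short. Hence the left side is at most $1+[U\text{ bad}]$. This is at most $\deg(U)$, since a moat of degree 1 is not bad. ∎

### 6.2 A linear program

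Let $\mathcal S$ be the family of sets $S$ of at most $k$ inner atoms with $\mathcal D(S)\ne\emptyset$. Say that $S$ *covers* $U$ if $\mathrm{sep}(U)\subseteq\mathcal D(S)$. The algorithm solves the following linear program of polynomial size:
$$\max\ \sum_{U\in\mathcal U}w_U\xi_U-\frac1\rho\sum_{S\in\mathcal S}p(S)x_S\quad\text{subject to}\quad\xi_U\le\sum_{S\text{ covers }U}x_S,\quad0\le\xi_U\le1,\quad x_S\ge0 .$$
Let $(x,\xi)$ be an optimal solution. For each $S\in\mathcal S$ we include the move that deletes $\mathcal D(S)$ at price $p(S)$, **with weight $x_S/\rho$**. Let $\Delta_S$ be its drop. Only one move is executed before we recurse, so overlaps between the sets $S$ do no harm.

**Lemma 9.**
$$\sum_{S\in\mathcal S}\frac{x_S}{\rho}\big(p(S)-\rho\Delta_S\big)\le(\rho-1)\Gamma_{\rm short}-w_{\rm short}+w_{\rm bad}+2\varepsilon M .$$

*Proof.* Suppose that $S$ covers $U$ and that $U$ is not bad. Some tree of $F^*$ has exactly one edge $e$ in $\delta(U)$. Every demand whose $F^*$-path uses $e$ belongs to $\mathrm{sep}(U)$, so the move for $S$ frees $e$. By packing, $\Delta_S$ is at least the sum of $w_U$ over the moats that $S$ covers and that are not bad. Hence
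$$\sum_Sx_S\Delta_S\ge\sum_{U\text{ not bad}}w_U\xi_U\ge\sum_{U}w_U\xi_U-w_{\rm bad}.$$
The left side of the lemma is therefore at most $w_{\rm bad}$ minus the optimal value of the program.

Setting $x_{S(B)}=1$ for every short bundle $B$, $\xi_U=1$ for every short moat $U$, and all other variables to zero gives a feasible solution. By (8) and (1), its value is at least
$$w_{\rm short}-(\Gamma_{\rm short}+2\varepsilon M)/\rho .$$
Now use $1/\rho\le\rho-1\le1$. ∎

## 7. Long trees

A *patch* is a set of at most $4k$ pairs of distinct vertices. Its cost is the sum of their distances in $G$. To *apply* a patch, set the edge costs on a fixed shortest path for each pair to zero, and keep the schedule unchanged. There are polynomially many patches. The cost of a family of patches is the sum of their costs.

Let $\mathcal L$ be a family of patches and let $t<t_1$. Link two awake vertices if they share a component at time $t$ in the original run, or in the run with any single patch of $\mathcal L$ applied. Let $n_{\mathcal L}(t)$ be the number of resulting connected classes of awake vertices, and put
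$$f(\mathcal L)=\int_{t_0}^{t_1}\big(n(t)-n_{\mathcal L}(t)\big)\,dt .$$
At time $t$, each patch defines a set of edges on the $n(t)$ active components. The integrand is the graphic-matroid rank of the union of these sets. Thus $f$ is monotone and submodular, $f(\emptyset)=0$, and $f$ can be evaluated in polynomial time.

**Lemma 10.** *One can efficiently find a family $\mathcal L$ such that, for every family $\mathcal L^*$,*
$$2f(\mathcal L)-\mathrm{cost}(\mathcal L)\ge f(\mathcal L^*)-\ln2\cdot\mathrm{cost}(\mathcal L^*).$$

*Proof.* Order all nonempty patches greedily by the ratio of marginal $f$-value to cost. Return the prefix, possibly empty, that maximizes $2f-\mathrm{cost}$.

Let $g$ be the piecewise linear function through the points $(\mathrm{cost},f)$ of the prefixes. Put $f^*=f(\mathcal L^*)$ and $c^*=\mathrm{cost}(\mathcal L^*)$; we may assume $c^*>0$. Monotonicity, submodularity and the greedy rule give $g'(b)\ge(f^*-g(b))/c^*$ between breakpoints. Hence $g(c^*\ln2)\ge f^*/2$. The claim follows because $2g(b)-b$ attains its maximum at a breakpoint. ∎

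The next lemma is our form of loss contraction. Terminals fall asleep at different times, so we decompose a tree into paths in order of lifetime and buy alternate levels of paths.

**Lemma 11.** *Let $Q$ be a tree in $G$ with at least one and at most $2k$ marked vertices. There is a patch $L$ such that*
$$\ln2\cdot\mathrm{cost}(L)+\int_0^{t_1}\nu(t)\,dt\le t_1+\tfrac35\,c(Q),$$
*where $\nu(t)$ is the number of components containing an awake marked vertex at time $t$ in the run with $L$ applied.*

*Proof.* Order the marked vertices as $v_0,\dots,v_q$ with $\tau_{v_0}\ge\dots\ge\tau_{v_q}$. Let $P_0$ be the single vertex $v_0$. For $i\ge1$, let $P_i$ be the path in $Q$ from $v_i$ to the first vertex $u_i$ of $P_0\cup\dots\cup P_{i-1}$. These paths are edge-disjoint. The *parent* of $i$ is the least $j$ with $u_i\in P_j$. This makes the indices a tree rooted at 0.

Declare either the even or the odd levels of this index tree *bought*. The vertices $v_i$ and $u_i$ divide $\bigcup_iP_i$ into fewer than $4k$ segments. Let $L$ consist of the end pairs of the segments on bought paths. Then
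$$\mathrm{cost}(L)\le\sum_{i\text{ bought}}c(P_i).$$
With $L$ applied, all division vertices on any one bought path share a component from time 0 on.

Fix $t<t_1$. The *leader* of a component counted by $\nu(t)$ is the least index $i$ such that $v_i$ lies in it. By our ordering, this $v_i$ is awake. A bought child of 0 is never a leader. So every leader other than 0 is an unbought index $i\ge1$ or a child of such an index. For an unbought $i\ge1$, let $\nu_i(t)$ be the number of leaders among $i$ and its children. Then $\nu(t)\le1+\sum_i\nu_i(t)$.

Suppose $\nu_i(t)\ge1$. Each of these $\nu_i(t)$ components meets $P_i$, since the children of $i$ are bought. The parent $j$ of $i$ is also bought, so the component of $u_i$ contains $v_j$. Because $j<i$, the vertex $v_j$ is awake, and its component is not one of those $\nu_i(t)$ components.

Thus at least $\nu_i(t)+1\ge2$ active components meet $P_i$. The path crosses the boundary of each of them at least twice, except that each of its two ends can save one crossing. Hence
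$$\sum_{U\text{ active at time }t}|P_i\cap\delta(U)|\ge2\nu_i(t).$$
Integrating and using packing gives $\int_0^{t_1}\nu_i\le c(P_i)/2$. So the left side of the lemma is at most
$$t_1+\ln2\sum_{i\text{ bought}}c(P_i)+\frac12\sum_{i\text{ unbought}}c(P_i).$$
The average of this bound over the two parities is at most $t_1+(\frac14+\frac{\ln2}2)c(Q)$, and $\frac14+\frac{\ln2}2<\frac35$. ∎

**Lemma 12.** *The family $\mathcal L$ from Lemma 10 satisfies*
$$2f(\mathcal L)-\mathrm{cost}(\mathcal L)\ge w_{\rm long}-(\rho-1)\Gamma_{\rm long}-O(\varepsilon)\Gamma .$$

*Proof.* Each long bundle $B$ has a spanning tree of cost at most $\Gamma(B)+2h(S(B))$. Mark one live terminal from each atom of $S(B)$.

We split this tree into edge-disjoint subtrees and assign each mark to one subtree containing it. Root the tree. While at least $k$ marks are unassigned, take a lowest vertex whose subtree has at least $k$ unassigned marks. Collect its own unassigned mark, if any, and then its child branches one at a time, until at least $k$ marks have been collected. Cut off these branches as one subtree. Any marks left at the end go to one last subtree. Each subtree receives at most $2k$ marks, and all but one receive at least $k$.

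There are at most $3\Gamma/s$ long bundles, and by (1) there are at most $\varepsilon M/t_0$ marks in total. So the family $\mathcal Q$ of all these subtrees satisfies
$$t_1|\mathcal Q|\le t_1\Big(\frac{3\Gamma}{s}+\frac{\varepsilon M}{kt_0}\Big)\le4\varepsilon\Gamma,\qquad\sum_{Q\in\mathcal Q}c(Q)\le\Gamma_{\rm long}+2\varepsilon M .$$
Apply Lemma 11 to each $Q$ with its assigned marks. Let $\nu_Q$ be the resulting function, and let $\mathcal L^*$ be the family of resulting patches.

Let $U$ be a long moat that is active at a time $t\in[t_0,t_1)$. It contains an end $v$ of a separated demand, with $v$ in a long bundle, and $v$ is awake. The mark in the atom of $v$ is awake before $t_0$ and shares a component with $v$ from $t_0$ on. So this mark lies in $U$ and is awake at time $t$.

Consequently, at most $\sum_Q\nu_Q(t)$ of the classes counted by $n_{\mathcal L^*}(t)$ meet a long moat active at time $t$. Each other class contains the awake vertices of some other active component. Therefore
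$$n_{\mathcal L^*}(t)\le n(t)-\#\{\text{long moats active at time }t\}+\sum_Q\nu_Q(t).$$
Integrating and applying Lemma 11, we get
$$f(\mathcal L^*)-\ln2\cdot\mathrm{cost}(\mathcal L^*)\ge w_{\rm long}-\tfrac35(\Gamma_{\rm long}+2\varepsilon M)-4\varepsilon\Gamma .$$
Lemma 10 and $3/5\le\rho-1$ complete the proof. ∎

## 8. Proof of Proposition 2

We add one last move, the *growth move*, **with weight 1**. It buys and applies all patches of $\mathcal L$, runs the two-stage schedule, and passes to the residual instance. Let $Y_{\rm tot}$ be the total growth of the original run. Monotonicity gives three facts about the patched run.

- Every component separating a demand is active, because it contains an original component that separates the same demand. So Lemma 3(c) applies.
- At every time there are at most as many active components as in the original run. For $t\in[t_0,t_1)$ there are at most $n_{\mathcal L}(t)$. So the total growth is at most $Y_{\rm tot}-f(\mathcal L)$.
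- The residual cost of $F^*$ is at most $c(F^*)-\Gamma$. The residual instance has fewer vertices, since Stage 1 contains a merge.

Hence this is a move, with price and drop
$$p_0=2Y_{\rm tot}-2f(\mathcal L)+\mathrm{cost}(\mathcal L),\qquad\Delta_0\ge\Gamma .$$
By (1), (4) and Lemma 4(b),
$$Y_{\rm tot}\le w_{\rm all}+\sum_Xz(X)+6\varepsilon M,$$
where $X$ ranges over the final outer components.

We now add up Lemmas 7, 9 and 12, and then use Lemma 8 and (7):
$$
\begin{aligned}
&p_0+\sum_X(p_X-\rho\Delta_X)+\sum_S\frac{x_S}\rho\big(p(S)-\rho\Delta_S\big)\\
&\quad\le\big(2w_{\rm all}-w_{\rm long}-w_{\rm short}+w_{\rm bad}\big)+(\rho-1)(\Gamma_{\rm long}+\Gamma_{\rm short})+\rho\,\Gamma_{\rm out}+O(\varepsilon)\Gamma\\
&\quad\le\rho\,\Gamma_{\rm in}+\rho\,\Gamma_{\rm out}+O(\varepsilon)\Gamma\\
&\quad\le(\rho+O(\varepsilon))\,\Delta_0 .
\end{aligned}
$$
All drops are nonnegative, so this gives the inequality of Proposition 2.

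It remains to check the running time. The moves and weights are computed without reference to $F^*$. Computing them takes polynomially many runs, polynomially many exact solutions of instances with at most $k^2$ demands, and one linear program.

Each run has polynomially many events. Each event time is an integer combination of costs and previously computed times, divided by an integer bounded in terms of $\varepsilon$ and $\rho$. So a move increases the bit length of the common denominator of the costs by at most a polynomial in $|V|$, and costs never increase. Encoding lengths therefore remain polynomial throughout the recursion. This proves Proposition 2 and Theorem 1. ∎
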